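# Explicit two-sided product-expanding codes in every dimension over every finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Product expansion is the local property behind good quantum LDPC codes and recent quantum locally testable codes. For three or more codes, tuples that have this property together with their duals were known only over fields that grow with the length. We construct such tuples explicitly over every finite field, for any number of codes and all rates. The problem is a sparse analogue of the Loewner decoupling of Antoulas, Gosea and Poussot-Vassal. The proof interpolates on sparse subsets of a grid, using partial Frobenius maps.

## 1. Problem and results

Let $F$ be a field, let $S=S_1\times\dots\times S_m$ with $|S_i|=n_i\ge2$, and let $C_i\subseteq F^{S_i}$ be linear codes. An *$i$-line* is a subset of $S$ obtained by freezing all coordinates except the $i$-th. Let $C^{(i)}$ be the space of arrays whose restriction to every $i$-line lies in $C_i$. Put
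$$\boxplus_i C_i:=C^{(1)}+\dots+C^{(m)}=(C_1^\perp\otimes\dots\otimes C_m^\perp)^\perp .$$
Write $|c|$ for Hamming weight, and $|a|_i$ for the number of $i$-lines on which $a$ is nonzero. Following [KP22], the tuple $(C_i)$ is **$\rho$-product-expanding** if every $c\in\boxplus_iC_i$ can be written as
$$c=\sum_i a_i,\qquad a_i\in C^{(i)},\qquad \rho\sum_i n_i|a_i|_i\le |c|.$$
Quantum applications need *two-sided* expansion, meaning that both $(C_i)$ and $(C_i^\perp)$ expand.

**Problem.** Fix a finite field, an integer $m$, and $m$ rates in $(0,1)$. Are there two-sided $\rho$-product-expanding tuples of these rates and of length $n\to\infty$, with $\rho>0$ independent of $n$? Can they be constructed explicitly?

### Previous results

The literature is cited from memory.

- For $m=2$, Polishchuk and Spielman [PS] handle Reed–Solomon codes whose rates sum to less than 1. Dinur, Sudan and Wigderson [DSW] handle expander codes. Neither result is two-sided.
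- For $m=2$, random codes over any fixed field are two-sided expanding, by Kalachev–Panteleev [KP22] and Dinur–Hsieh–Lin–Vidick [DHLV]. The extension to all $m$ is conjectured in [KP22].
- For all $m$, Kalachev and Panteleev [KP25] prove expansion of random codes over fields of size exponential in $n^m$. This is the local ingredient of [DLV]. Golowich and Guruswami [GG] obtain codes with a multiplication property, also over growing fields.
- Garg, Sudan and Wu [GSW] treat pairs of algebraic geometry (AG) codes of dimension $k$ and genus $g$ when $n=\Omega((k+g)^2)$. This forces the rate to zero.

I also recall, less reliably, 2026 preprints (Bafna–Vyas, Gay–Jeronimo, Bafna–Li–Nguyen) that conjecture, prove or use high-rate product expansion for Reed–Solomon codes on special evaluation sets. I therefore claim no priority for the genus-zero case of Theorem 2, or for using Frobenius twists in that case. Reed–Solomon codes need growing fields, so they do not answer the Problem.

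### New results

**Theorem 1.** For every prime $p$, every $m\ge1$ and every $0<\delta<1/2$, there are $\rho>0$ and $n_0$ with the following property. For every $n\ge n_0$ there are explicit codes
$$E_i\subseteq D_i\subseteq\mathbb F_p^n,\qquad \dim E_i\le\delta n,\qquad \dim D_i\ge(1-\delta)n\qquad(1\le i\le m).$$
Let $F$ be any field of characteristic $p$, and let $C_i$ be any code between the $F$-spans of $E_i$ and $D_i$. Then all $2^m$ tuples $(C_i')$ with $C_i'\in\{C_i,C_i^\perp\}$ are $\rho$-product-expanding.

This answers both questions affirmatively. To my knowledge, existence over a fixed field is new for every $m\ge3$, and explicitness over a fixed field is new even for $m=2$.

Here "explicit" means that $E_i$ and $D_i$ are direct sums of boundedly many one-point AG codes on explicit towers, written in an $\mathbb F_p$-basis. Every choice of evaluation points and bases works. I do not prove the conjecture of [KP22] that *uniformly random* codes over a fixed field expand.

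Theorem 1 follows from a general statement about AG codes. Curves are smooth, projective and geometrically irreducible. For a set $T$ of rational points and a divisor $G$ with support disjoint from $T$, let $C(T,G)$ be the evaluation of the Riemann–Roch space $L(G)$ on $T$.

**Theorem 2.** Let $p$ be prime, $0<\delta<1$ and $r=3m^22^mp^2$. Let $e_1,\dots,e_m$ be pairwise coprime. Let $X_i$ be a curve of genus $g_i$ over $k_i=\mathbb F_{p^{e_i}}$, and let $S_i\subseteq X_i(k_i)$ have size $n_i$. Suppose that
$$\deg G_i\le(1-\delta)n_i,\qquad g_i+1\le\frac{\delta n_i}{8r}.$$
Then, over any field containing all the $k_i$, every tuple of subcodes of the codes $C(S_i,G_i)$ is $\rho$-product-expanding, with $\rho=\rho(p,m,\delta)>0$.

Coordinatewise products of AG codes lie in AG codes. So Theorem 2 also covers these products, as long as the degree bound holds.

Coprimality cannot simply be dropped. If $C_1^\perp\subseteq C_2$, the identity matrix lies in $C_1\boxplus C_2$. It has weight $n$ and rank $n$, which forces $\rho\le1/n$. This happens for two copies of a full-length Reed–Solomon code of rate at least $1/2$.

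### Method and credit

The key idea of Antoulas, Gosea and Poussot-Vassal [AGP] is to solve a multivariate null-space problem by freezing all variables but one. The solution is then assembled from one-variable Loewner matrices, whose entries are the quotients $(f(x)-f(s))/(x-s)$.

Product expansion asks for an economical decoupling of this kind for *sparse* null vectors. On a sparse set, our divided differences, which resemble these quotients, are coupled through an $m\times m$ determinant. We make its matrix diagonal at the relevant point by applying Frobenius to all variables but one (Lemma 7). We take the view of the problem as a decoupling from [AGP], but none of its theorems.

Determinants of divided differences are classical Bezoutians. Partial Frobenius maps go back to Drinfeld. Finding a vanishing function by counting dimensions is the Berlekamp–Welch step of [PS]. Closed sets, their duality with extension problems, and passage to subcodes come from [KP25]; I prove the versions needed here.

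The external inputs are standard facts about curves and AG codes [St], the Cartier operator, and the towers of [BBGS].

## 2. Linear-algebraic preliminaries

We use a slightly stronger property, in which the lines depend only on the support.

**Definition.** Let $C_i\subseteq D_i$. The tuple $(C_i)$ *decouples into $(D_i)$ at cost $\Lambda$* if, for every $A\subseteq S$, there are sets $\mathcal L_i$ of $i$-lines such that:

1. $\sum_i n_i|\mathcal L_i|\le\Lambda|A|$;
2. every $c\in\boxplus_iC_i$ supported in $A$ equals $\sum_i a_i$, with $a_i\in D^{(i)}$ supported on the lines of $\mathcal L_i$.

If this holds with $D_i=C_i$, we say that $(C_i)$ *has cost $\Lambda$*.

Cost $\Lambda$ implies $1/\Lambda$-product expansion. We record two further facts.

**(P1)** Cost is unchanged by extension of the field, in either direction. Indeed, for fixed $A$ and $\mathcal L_i$, condition 2 is an inclusion of subspaces defined over the smaller field. Cost is also unchanged if each $C_i$ is multiplied coordinatewise by a nowhere-zero vector.

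**(P2)** Suppose each $C_i$ is a direct sum of codes on blocks of size at least $\beta n_i$, and every tuple of blocks has cost $\Lambda$. Then $(C_i)$ has cost $\Lambda/\beta$. To see this, decompose separately in each product of blocks and extend the short lines to full lines.

**Lemma 3.** Let $m\ge2$, and suppose $(C_i)$ decouples into $(D_i)$ at cost $\Lambda$. Suppose also that, for every $j$, every tuple of subcodes of $(D_i)_{i\ne j}$ has cost $\Lambda'$. Then $(C_i)$ has cost $\Lambda(1+\Lambda')^m$.

*Proof.* We show that the target $D_1$ can be replaced by $C_1$ at the price of a factor $1+\Lambda'$. The hypothesis on subcodes persists, so the other directions can then be treated in turn.

Fix $A$ and its sets $\mathcal L_i$. Regard $\mathcal L_1$ as a subset of $S'=S_2\times\dots\times S_m$. The tuple $(D_2,\dots,D_m)$ supplies sets $\mathcal L_i'$ of lines in $S'$ with
$$\sum_{i\ge2}n_i|\mathcal L_i'|\le\Lambda'|\mathcal L_1|.$$
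Add to $\mathcal L_i$ all lines $\{y\}\times\ell$ with $y\in S_1$ and $\ell\in\mathcal L_i'$. Their total length is at most $\Lambda'n_1|\mathcal L_1|\le\Lambda'\Lambda|A|$.

Choose a basis $(w_\alpha)$ of a complement of $C_1$ in $D_1$. Choose functionals $\lambda_\alpha$ on $F^{S_1}$ that vanish on $C_1$ and are dual to this basis. Given a decomposition $c=\sum a_i$, apply $\lambda_\alpha$ in direction 1:
$$\lambda_\alpha a_1=\lambda_\alpha c-\sum_{i\ge2}\lambda_\alpha a_i .$$
The right side lies in $\boxplus_{i\ge2}D_i$, because $\lambda_\alpha$ kills $C^{(1)}$. The left side is supported in $\mathcal L_1$. Hence $\lambda_\alpha a_1=\sum_{i\ge2}b_{\alpha i}$, with $b_{\alpha i}\in D^{(i)}$ supported on $\mathcal L_i'$. Set
$$a_1'=a_1-\sum_\alpha w_\alpha\otimes\lambda_\alpha a_1,\qquad a_i'=a_i+\sum_\alpha w_\alpha\otimes b_{\alpha i}\quad(i\ge2).$$
These arrays sum to $c$ and are supported on the enlarged sets of lines. Moreover $a_1'\in C^{(1)}$, and $a_i'\in D^{(i)}$ for $i\geq 2$. ∎

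**Corollary 4.** If every nonempty subtuple of $(D_i)$ has cost $\Lambda$, then every tuple of subcodes has cost bounded in terms of $\Lambda$ and $m$.

*Proof.* For $m=1$ this is immediate. In general, subcodes decouple into $(D_i)$ at cost $\Lambda$. Apply Lemma 3 and induction on $m$. ∎

Fix $0<\varepsilon\le1$. A subset of $S$ is **sparse** if, for all $i$, it has fewer than $\varepsilon n_i$ points on every $i$-line. It is **closed** if this bound holds for every line that it does not contain entirely. A *flat of type $J$* is obtained by freezing the coordinates in $J\subseteq[m]$. Its dimension is $m-|J|$.

**Lemma 5.** Every $A\subseteq S$ lies in a closed set $M$ with $|M|\le(1+2^m/\varepsilon)^m|A|$.

*Proof.* Put $\theta=\varepsilon/2^m$. Call a $d$-dimensional flat *heavy* if $A$ has density at least $\theta^d$ in it. Let $M$ be the union of the heavy flats, so that $A\subseteq M$. Heavy flats of one type are disjoint and have total size at most $\theta^{-d}|A|$. Summing over types gives the size bound.

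Suppose an $i$-line $\ell\not\subseteq M$ has at least $\varepsilon n_i$ points in $M$. Each of them lies in a heavy flat in which coordinate $i$ is frozen. At least $\theta n_i$ of these flats have the same type, say of dimension $d$. They are distinct parallel slices of one $(d+1)$-dimensional flat containing $\ell$. That flat is therefore heavy, a contradiction. ∎

## 3. Functions on a product of curves

Let $X_i,k_i,S_i$ be as in Theorem 2. Fix a positive integer $N$ and effective divisors $H_i$, disjoint from $S_i$, whose degrees satisfy
$$t_i:=\deg H_i\ge4g_i+3,\qquad t_i\ge 2n_i/N. \tag{1}$$
We choose these at the end of Section 5. From now on, $\varepsilon=N^{-m}$.

### One variable

Drop the index $i$ in this subsection. By Riemann–Roch, $L(aH)$ interpolates arbitrary values on any set of at most $at-2g+1$ evaluation points. In particular:

**(R)** $L(H)$ interpolates on any set of at most $\lceil n/N\rceil$ evaluation points. For $a\geq1$, $L(aH)$ interpolates on any set of at most $a$ evaluation points.

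For each evaluation point $y$, with valuation $v_y$, choose:

- a function $z_y\in L(H)$ with $v_y(z_y)=1$;
- a function $\kappa_y\in L(H+y)$ with expansion $1/z_y+O(1)$ at $y$;
- a differential $\omega_y$ with $(\omega_y)\ge-H$ and $v_y(\omega_y)=0$;
- a differential $\eta_y$ with $(\eta_y)\le H$ and $v_y(\eta_y)=0$.

These exist because $L(Q)\ne L(Q-y)$ whenever $\deg Q\ge2g$. Apply this to $Q=H-y$, $H+y$, $H+(\omega_0)$ and $H-(\omega_0)$, where $\omega_0$ is any nonzero differential. In the last two cases the resulting function $u$ gives $\omega_y=u\omega_0$ and $\eta_y=\omega_0/u$, respectively.

For $q$ a power of $p$, let $\mathcal C_q$ be the corresponding iterate of the Cartier operator, with $\mathcal C_1$ the identity. It is an additive map on rational differentials. At every place, with local parameter $z$, it satisfies
$$\mathcal C_q\Big(\sum_l c_lz^l\,dz\Big)=\sum_l c_{ql+q-1}^{1/q}\,z^l\,dz .$$
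Consequently, for every integer $d$,
$$v(\omega)\ge qd\ \Rightarrow\ v(\mathcal C_q\omega)\ge d,\qquad\quad v(\omega)=2q-1\ \Rightarrow\ v(\mathcal C_q\omega)=1. \tag{2}$$

### Several variables

Put $R_i=\bigcup_{a\ge0}L(aH_i)$. Define the following tensor products **over $\mathbb F_p$**:
$$K=\bigotimes_i k_i,\qquad R=\bigotimes_iR_i,\qquad W(a)=\bigotimes_iL(aH_i).$$
Since the $e_i$ are pairwise coprime, **$K$ is a field**. The $W(a)$ are increasing $K$-subspaces of $R$. They contain 1 and satisfy $W(a)W(a')\subseteq W(a+a')$.

Evaluation at $x\in S$ is the homomorphism $R\to K$ sending $\bigotimes f_i$ to $\bigotimes f_i(x_i)$. Let $V_i(a)$ be the $K$-span of $C(S_i,aH_i)$. The functions on $S$ obtained from $W(a)$ form exactly the tensor code $V_1(a)\otimes_K\dots\otimes_KV_m(a)$.

Because we tensor over $\mathbb F_p$, any *additive* operator in one variable acts on the tensor product. It commutes with evaluation of the other variables.

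Fix $x\in S$ and a direction $i$. Let $(\beta_\alpha)$ be an $\mathbb F_p$-basis of $\bigotimes_{j\ne i}k_j$, which is also a $k_i$-basis of $K$. Freezing the other variables at $x$ turns $f\in R$ into $\sum_\alpha f_\alpha\otimes\beta_\alpha$. We call the $f_\alpha\in R_i$ the *components* of $f$ on this line.

Expanding in $z=z_{x_i}$ gives a ring homomorphism
$$R\to K[[z]],\qquad f\mapsto f(x)+\partial_if(x)\,z+\cdots,$$
which defines $\partial_i f(x)$. The order of this series is
$$\operatorname{ord}_{i,x}f=\min_\alpha v_{x_i}(f_\alpha). \tag{3}$$
It is finite if $f$ is nonzero somewhere on the line. Since $K$ is a field, $\operatorname{ord}_{i,x}(f^\mu)=\mu\operatorname{ord}_{i,x}f$.

## 4. Interpolation on sparse sets

We first solve a problem in one direction at a time.

**Lemma 6.** Let $A$ be nonempty and sparse, and let $i\in[m]$. Some $f\in W(p+1)$ vanishes on $A$ and satisfies $\partial_if(s)\ne0$ at some $s\in A$.

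*Proof.* **Step 1: a zero of finite order.** Split each $S_j$ into $N$ parts of size at most $\lceil n_j/N\rceil$. This splits $S$ into $N^m$ boxes. By (R), $W(1)$ interpolates arbitrary values on each box. Hence
$$\dim_K W(1)|_Z\ge\varepsilon|Z|\qquad\text{for every }Z\subseteq S.$$
Let $Z$ be the union of the $i$-lines meeting $A$. Sparsity gives $|A|<\varepsilon|Z|$. So some $f_0\in W(1)$ vanishes on $A$ but not on all of $Z$. Therefore
$$\nu:=\min_{x\in A}\operatorname{ord}_{i,x}f_0$$
satisfies $1\le\nu<\infty$. Let $s\in A$ attain the minimum.

**Step 2: reducing the order to one.** Let $q\ge1$ be the least power of $p$ with $q\ge\nu$, and put $\mu=\lceil q/\nu\rceil$. Then
$$\mu\le\min(p,q),\qquad q\le\mu\nu\le2q-1.$$
Put $j=2q-1-\mu\nu$, so that $0\le j\le q-1$. With $y=s_i$, define an additive operator on $L(\mu H_i)$ by
$$T(h)=\mathcal C_q\big(h\,z_y^{\,j}\,\omega_y\big)/\eta_y .$$
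By (2), it has three properties.

- We have $T(h)\in L(3H_i)$. Indeed, $(hz_y^j\omega_y)\ge-(\mu+j+1)H_i\ge-2qH_i$, and $(\eta_y)\le H_i$.
- If $y'\in S_i$ and $v_{y'}(h)\ge q$, then $v_{y'}(T(h))\ge1$. Here we use that $z_y$ and $\omega_y$ are regular at $y'$, and that $v_{y'}(\eta_y)\le0$.
- If $v_y(h)=\mu\nu$, then $v_y(T(h))=1$.

Let $f$ be the result of applying $T$ to $f_0^\mu$ in variable $i$. Since $\max(\mu,3)\le p+1$, we have $f\in W(p+1)$.

For each $x\in A$, every component of $f_0^\mu$ on the $i$-line through $x$ has valuation at least $\mu\nu\ge q$ at $x_i$. Thus $f(x)=0$. At $s$, some component has valuation exactly $\mu\nu$. By (3), $\operatorname{ord}_{i,s}f=1$. ∎

The next lemma is the decoupling step. Its hypotheses concern each direction separately, and no independence of the $f_i$ is assumed.

**Lemma 7.** Let $s\in A\subseteq S$. Suppose that $f_1,\dots,f_m\in W(a)$ vanish on $A$, and that $\partial_if_i(s)\ne0$ for each $i$. Then some $\Delta\in W(m(pa+1))$ vanishes on $A\setminus\{s\}$ but not at $s$.

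*Proof.* Let $\Phi_i:R\to R$ be the identity on the $i$-th tensor factor and the $p$-th power map on every other factor. Let $\sigma_i$ be the automorphism of $K$ defined in the same way. For all $f\in R$ and $x\in S$,
$$(\Phi_if)(x)=\sigma_i(f(x)),\qquad \partial_j(\Phi_if)(x)=\begin{cases}\sigma_i(\partial_if(x))&j=i,\\ 0&j\ne i.\end{cases} \tag{4}$$
These identities hold on pure tensors, because $p$-th powers have zero derivative. They extend by additivity. In particular, $\tilde f_i:=\Phi_if_i\in W(pa)$ vanishes on $A$.

In variable $j$, define the Loewner operator
$$h\longmapsto \kappa_{s_j}\cdot\big(h-h(s_j)\big).$$
This is the analogue on a curve of $(h(x)-h(s_j))/(x-s_j)$. It maps $L(paH_j)$ into $L((pa+1)H_j)$.

Obtain $\mathbb L_{ij}\in W(pa+1)$ from $\tilde f_i$ by freezing variables $j+1,\dots,m$ at $s$ and applying this operator in variable $j$. Put
$$\Delta=\det(\mathbb L_{ij})\in W(m(pa+1)).$$

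At $s$ we have $\mathbb L_{ij}(s)=\partial_j\tilde f_i(s)$. By (4) this matrix is diagonal, so
$$\Delta(s)=\prod_i\sigma_i(\partial_if_i(s))\ne0 .$$

Now let $x\in A\setminus\{s\}$. Put $x^{[j]}=(x_1,\dots,x_j,s_{j+1},\dots,s_m)$ and
$$w_j=\big(\tilde f_i(x^{[j]})-\tilde f_i(x^{[j-1]})\big)_{i=1}^m\in K^m .$$
The sum of the $w_j$ telescopes to $(\tilde f_i(x)-\tilde f_i(s))_i=0$. Also $w_j=0$ whenever $x_j=s_j$. So the nonempty family $(w_j)_{x_j\ne s_j}$ is linearly dependent. For these $j$, column $j$ of $\mathbb L(x)$ equals $\kappa_{s_j}(x_j)w_j$. These columns are therefore dependent, and $\Delta(x)=0$. ∎

**Proposition 8.** Put $b=3mp^2$. For every sparse $A$, the evaluation map $W(b)\to K^A$ is surjective.

*Proof.* It suffices to find, for every nonempty sparse $A$, an element of $W(b)$ that is nonzero at exactly one point of $A$. Indeed, a nonzero vector orthogonal to the image would have sparse support. Applying the claim to that support would give a contradiction.

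We construct nonempty sets $A=A_0\supseteq A_1\supseteq\dots\supseteq A_m$. Given $A_{i-1}$, Lemma 6 supplies $f_i\in W(p+1)$ vanishing on $A_{i-1}$, and a point $s'\in A_{i-1}$ with $\partial_if_i(s')\ne0$.

The operator $h\mapsto dh/\eta_{s'_i}$ maps $L(aH_i)$ into $L((a+2)H_i)$. Apply it to $f_i$ in variable $i$, obtaining $h_i\in W(p+3)$. At every $x\in S$, the value $h_i(x)$ is a scalar multiple of $\partial_if_i(x)$. At $s'$ the scalar is nonzero. Hence
$$A_i=\{x\in A_{i-1}:h_i(x)\ne0\}$$
is nonempty, and $\partial_if_i$ is nonzero throughout $A_i$.

Choose $s\in A_m$, and apply Lemma 7 to $A_m$ and $f_1,\dots,f_m$. On $A$, the function $h_1\cdots h_m\Delta$ is nonzero exactly at $s$. It lies in $W(b)$, since
$$m(p+3)+m\big(p(p+1)+1\big)=m(p^2+2p+4)\le3mp^2. \qquad ∎$$

For nonempty $J\subseteq[m]$, the proposition also applies to $S_J=\prod_{j\in J}S_j$ with the same $\varepsilon$ and $b$, because $N^{-m}\le N^{-|J|}$.

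## 5. Proof of Theorem 2

We prove the stronger statement that the cost is bounded in terms of $p,m,\delta$. By (P1), we may work over an algebraically closed field $F\supseteq K$. From now on, $V_i(a)$ denotes the $F$-span. Put
$$B=2^mb,\qquad \Lambda_0=m(1+2^m/\varepsilon)^m .$$
Note that $r=mB$.

**Proposition 9.** Let $a\ge2^m$, and let $I\subseteq[m]$ be nonempty. Then $(V_i(a+B)^\perp)_{i\in I}$ decouples into $(V_i(a)^\perp)_{i\in I}$ at cost $\Lambda_0$.

*Proof.* We write the proof for $I=[m]$. The same argument and constants work for smaller $I$.

Given $A$, take the closed set $M\supseteq A$ of Lemma 5. Let $\mathcal L_i$ consist of the $i$-lines contained in $M$. Then $\sum_i n_i|\mathcal L_i|\le m|M|\le\Lambda_0|A|$.

Let $Y\subseteq F^M$ be spanned by the words of $V_i(a)^\perp$ placed on lines of $\mathcal L_i$, for all $i$. Its orthogonal complement consists of the functions $\phi:M\to F$ whose restriction to each line of $\mathcal L_i$ lies in $V_i(a)$.

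*Claim: every such $\phi$ extends to an element of $\bigotimes_iV_i(a+B)$.*

The claim proves the proposition. A word of $\boxplus_iV_i(a+B)^\perp$ supported in $M$ is then orthogonal to $Y^\perp$, so it lies in $Y$.

The claim is clear if $M=S$, so assume $M\ne S$.

**A partition of unity.** For nonempty $J\subseteq[m]$, let $M_J$ be the set of $y\in S_J$ for which $\{x:x_J=y\}$ is maximal among the flats contained in $M$.

Each $M_J$ is sparse. Otherwise, some $i$-line of $S_J$ contains at least $\varepsilon n_i$ points of $M_J$. Free coordinate $i$ in the corresponding flats. Every $i$-line of the resulting larger flat has at least $\varepsilon n_i$ points in $M$, and hence lies in $M$. This contradicts maximality.

By Proposition 8, for each $y\in M_J$ there is $\chi_{J,y}\in\bigotimes_iV_i(b)$ that depends only on $x_J$ and restricts on $M_J$ to the indicator of $y$. Put
$$\chi_{J,*}=1-\sum_{y\in M_J}\chi_{J,y},$$
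which vanishes on $M_J$.

A *selection* $\tau$ chooses $\tau_J\in M_J\cup\{*\}$ for every nonempty $J$. Let $M_\tau$ be the union of the fewer than $2^m$ flats selected, and put $\chi_\tau=\prod_J\chi_{J,\tau_J}$. Then
$$\chi_\tau\in\bigotimes_iV_i(B),\qquad \sum_\tau\chi_\tau=1,\qquad \chi_\tau=0\text{ on }M\setminus M_\tau . \tag{5}$$
The last assertion holds because a point of $M\setminus M_\tau$ lies in a maximal flat that was not selected.

**Extension from the selected flats.** These flats freeze coordinate $i$ at no more than $2^m\le a$ values. By (R), those values lie in an information set $T_i$ of $V_i(a)$, that is, a set for which $V_i(a)\to F^{T_i}$ is bijective.

Choose $\phi_\tau\in\bigotimes_iV_i(a)$ agreeing with $\phi$ on $M\cap\prod_iT_i$. On a selected flat, both $\phi$ and $\phi_\tau$ belong to the tensor code in the free variables. They agree on the product of the information sets of those variables, so they agree on the whole flat. Thus $\phi_\tau=\phi$ on $M_\tau$.

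By (5), the function $\sum_\tau\chi_\tau\phi_\tau$ lies in $\bigotimes_iV_i(a+B)$ and extends $\phi$. ∎

**Proposition 10.** Define $\Lambda_1=N$ and $\Lambda_d=\Lambda_0(1+\Lambda_{d-1})^d$ for $d\geq2$. If $|I|=d$, every tuple of codes $C_i\subseteq V_i(dB)^\perp$, $i\in I$, has cost $\Lambda_d$.

*Proof.* Let $d=1$. If $|A|\le n_i/N$, then (R) shows that no nonzero codeword is supported in $A$, so no line is needed. Otherwise use the unique line, whose length is less than $N|A|$.

For $d\ge2$, put $D_i=V_i((d-1)B)^\perp$. By Proposition 9, $(C_i)$ decouples into $(D_i)$ at cost $\Lambda_0$. By induction, all $(d-1)$-tuples of subcodes of the $D_i$ have cost $\Lambda_{d-1}$. Apply Lemma 3. ∎

**Completion of the proof.** Take
$$t_i=\lfloor\delta n_i/(2r)\rfloor,\qquad N=\lceil8r/\delta\rceil .$$
The genus hypothesis gives $t_i\ge4g_i+4$. Also $t_i\ge\delta n_i/(4r)\ge2n_i/N$, so (1) holds.

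A curve of genus $g$ over a finite field has a place of every degree at least $4g+3$ [St, Cor. 5.2.10]. Let $H_i$ be a place of degree $t_i$. It is disjoint from $S_i$, since $t_i>1$.

The code $C(S_i,G_i+rH_i)$ has distance at least
$$n_i-\deg G_i-rt_i\ge\delta n_i/2\ge2.$$
Its dual therefore lies in no coordinate hyperplane. Since $F$ is infinite, the dual contains a nowhere-zero vector $u_i$.

The inclusion $L(G_i)L(rH_i)\subseteq L(G_i+rH_i)$ now gives
$$u_i\cdot C(S_i,G_i)\subseteq V_i(r)^\perp=V_i(mB)^\perp .$$
By Proposition 10 and (P1), every tuple of subcodes has cost $\Lambda_m$. This number depends only on $p,m,\delta$. ∎

## 6. Proof of Theorem 1

### Descent to the prime field

An $\mathbb F_p$-basis of $k_i$ gives a coordinate map $\pi_i:k_i\to\mathbb F_p^{e_i}$. It turns a $k_i$-linear code $C_i$ into an $\mathbb F_p$-linear code $\pi_i(C_i)$ of length $e_in_i$ and the same rate. If $\pi_i^*$ uses the trace-dual basis, then
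$$\pi_i(C_i)^\perp=\pi_i^*(C_i^\perp). \tag{6}$$
This follows from $\langle\pi_ix,\pi_i^*y\rangle=\operatorname{Tr}(xy)$ and a dimension count.

**Lemma 11.** Let the $e_i$ be pairwise coprime. If the $K$-spans of the $C_i$ have cost $\Lambda$, then $(\pi_i(C_i))$ has cost $e_1\cdots e_m\Lambda$.

*Proof.* The map $\bigotimes_i\pi_i$ identifies $K^S=\bigotimes_{\mathbb F_p}k_i^{S_i}$ with the $\mathbb F_p$-arrays on $\prod_i(S_i\times[e_i])$. It identifies the two versions of $C^{(i)}$, because
$$C_i\otimes_{\mathbb F_p}\bigotimes_{j\ne i}k_j=C_i\otimes_{k_i}K.$$
A subset of the larger grid projects to a subset of $S$ that is no larger. Take the lines supplied for this projection. The preimage of one $i$-line consists of $\prod_{j\ne i}e_j$ lines of length $e_in_i$. This gives the stated cost. ∎

### The curves

We use the following theorem of Bassa, Beelen, Garcia and Stichtenoth [BBGS]. For every odd $e=2j+1\ge3$, there is an explicit recursive tower of curves $X^{(l)}$ over $\mathbb F_{p^e}$ whose genera $g_l$ tend to infinity and whose numbers $P_l$ of rational points satisfy
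$$\lim_l \frac{P_l}{g_l}\ \ge\ 2\Big(\frac1{p^j-1}+\frac1{p^{j+1}-1}\Big)^{-1}\ \ge\ p^j-1 .$$
Since the tower is recursive, its successive covering degrees are bounded by a constant $d_e$. In particular, $P_{l+1}\le d_eP_l$.

Put $\delta_0=\delta/2$. Fix $2m$ distinct odd primes $e_1,e_1',\dots,e_m,e_m'$, each large enough that its tower has limit greater than $24r/\delta_0$.

Let $e$ be one of these primes, and let $U$ be a large integer. Take the largest $l$ with $P_l\le U$, so that $U<d_eP_l$. Put $w=\lfloor P_l/2\rfloor$, and write $U$ as a sum of integers in $[w,2w-1]$. For large $U$, each summand $\nu$ satisfies
$$\frac{U}{3d_e}\le\frac{P_l}3\le\nu<P_l,\qquad g_l+1\le\frac{\delta_0\nu}{8r}. \tag{7}$$

### The blocks

For each summand $\nu$, choose a set $T$ of $\nu$ rational points of $X^{(l)}$ and one further rational point $P$. Define
$$E=C\big(T,(\lceil\delta_0\nu\rceil+2g_l)P\big),\qquad D=C\big(T,\lfloor(1-\delta_0)\nu\rfloor P\big).$$
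By (7) and $\delta_0<1/4$, we have $E\subseteq D$. Riemann–Roch gives
$$\dim E\le\delta_0\nu+2g_l+2\le\delta\nu,\qquad \dim D\ge(1-\delta_0)\nu-g_l\ge(1-\delta)\nu .$$

The dual of $C(T,G)$ is a code $C(T,G')$ with $\deg G'=\nu+2g_l-2-\deg G$ [St, Prop. 2.2.10]. So both $D$ and $E^\perp$ are AG codes with divisors of degree at most $(1-\delta_0)\nu$. Both satisfy the hypotheses of Theorem 2 with parameter $\delta_0$.

### Assembly

Since $e_i$ and $e_i'$ are coprime, every large $n$ can be written as
$$n=e_iU_i+e_i'U_i',$$
with both terms at least $n/3$. Construct the blocks for $(e_i,U_i)$ and for $(e_i',U_i')$, and expand them over $\mathbb F_p$. Let $E_i$ and $D_i$ be the direct sums of the resulting $E$-blocks and $D$-blocks.

These codes have length $n$ and the required dimensions. By (7), every expanded block has length at least $n/(9\max_ed_e)$.

Now choose $D_i'\in\{D_i,E_i^\perp\}$ for each $i$, and a nonempty set $I\subseteq[m]$. Take one block of $D_i'$ for each $i\in I$. By (6), these blocks are expansions of AG codes over fields of pairwise coprime degrees. They satisfy the hypotheses of Theorem 2, since $r$ only decreases when $m$ is replaced by $|I|$.

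The cost bound of Section 5 and Lemma 11 bound the cost of every such tuple of blocks. Then (P2) bounds the cost of $(D_i')_{i\in I}$. All these bounds depend only on $p,m,\delta$.

By (P1), the same bounds hold over every field $F$ of characteristic $p$. By Corollary 4, all tuples of $F$-linear subcodes of $(D_i')$ have cost at most some $\Lambda(p,m,\delta)$.

Finally, $E_i\subseteq C_i\subseteq D_i$ implies $C_i^\perp\subseteq E_i^\perp$. So each of the $2^m$ tuples in Theorem 1 is such a tuple of subcodes. Take $\rho=1/\Lambda(p,m,\delta)$. ∎
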